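\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\def\A{\mathbb A}\def\B{\mathbb B}\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}
\def\id{\mathrm{id}}\def\Diff{\mathrm{Diff}}\def\Div{\operatorname{div}}
\def\Int{\operatorname{int}}\def\qand{\quad\text{and}\quad}
\newtheorem{theo}{Theorem}\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{corollary}[theo]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{problem}[proposition]{Problem}
\newtheorem{question}[proposition]{Question}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\begin{document}
\title{Every conservative diffeomorphism is a renormalization of a conservative close to identity map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

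\begin{abstract}
We show that every symplectic or volume preserving diffeomorphism of a ball of dimension at least $2$, preserving the orientation, is exactly a renormalization of a map of the same kind which is arbitrarily $C^\infty$-close to the identity. If $M$ is a compact connected manifold other than a point or an interval, we show that every volume preserving diffeomorphism of $\R/\Z\times M$ compactly isotopic to the identity is a total renormalization of a close to identity map preserving the same volume. This answers questions of Berger, Gourmelon and Helfter. The second result has no symplectic counterpart on tori of dimension at least $4$. As an application, the identity of the $2$-torus is a $C^\infty$-limit of diffeomorphisms which preserve the Lebesgue measure, are ergodic for it, and have positive metric entropy.
\end{abstract}
\tableofcontents

\section*{Introduction}
\subsection{Statements of the main theorems}
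Let $\B^d$ be the closed unit ball of $\R^d$ and $\T=\R/\Z$. All maps are of class $C^\infty$, and closeness refers to the $C^\infty$-topology unless another one is named. A map is \emph{conservative} if it preserves a volume fixed in advance.

\begin{definition}[Primitive renormalization]
An embedding $G:\B^d\to\R^d$ is a \emph{primitive renormalization} of $g\in\Diff(\B^d)$ if there are $N\ge2$ and an embedding $\psi:\B^d\cup G(\B^d)\to\B^d$ such that $g^i(\psi(\B^d))$ is disjoint from $\psi(\B^d)$ for $0<i<N$, and
\[g^N\circ\psi=\psi\circ G\quad\text{on }\B^d.\]
\end{definition}

\begin{problem}\label{problem}
Which maps are renormalizations of conservative, or symplectic, close to identity maps?
\end{problem}

Without the constraint on the volume, the question goes back to Ruelle and Takens \cite{RT71}, see also \cite{NRT78}. They realized arbitrary dynamics near the identity, in a $C^r$-topology whose order is bounded by the dimension. Turaev \cite{Tur15} removed the bound on $r$ for a dense set of maps. Berger, Gourmelon and Helfter \cite{BGH25} then reached every map, and left open the conservative and symplectic cases.

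Two kinds of results are known in these cases. The first kind holds in the $C^\infty$-topology, but only \emph{approximates} a given symplectic map. This is due to Gonchenko, Shilnikov and Turaev \cite{GST07} for the disk, following \cite{Tur03}; see also \cite{GT10}, and \cite{BT25b} for higher dimensions. Berger and Turaev \cite{BT19} refined it by realizing the composition of an arbitrary vertical shear with any map in a dense set. The second kind is exact, but again limited by the dimension. Fayad and Saprykina \cite{FS21} realized every conservative diffeomorphism of $\B^d$ by a conservative map which is $C^{d+\varepsilon}$-close to the identity, for $\varepsilon<(d+1)^{-4}$.

Our first result is exact and holds in the $C^\infty$-topology, so it solves Problem \ref{problem}.

\begin{theo}\label{thmA}
Let $d\ge2$ and let $G:\B^d\to\R^d$ be a volume and orientation preserving (resp.\ symplectic) embedding. Every neighborhood of $\id\in\Diff^\infty(\B^d)$ contains a volume preserving (resp.\ Hamiltonian) map $g$, supported in $\Int\B^d$, of which $G$ is a primitive renormalization. The embedding $\psi$ can be taken affine, and in the symplectic case a homothety.
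\end{theo}

A primitive renormalization may describe only a tiny part of the phase space. The following notion, from \cite{BGH25}, accounts for all the orbits.

\begin{definition}[Total renormalization]\label{deftotal}
A diffeomorphism $G$ of a manifold $V$ is a \emph{total renormalization} of $g\in\Diff(V)$ if there are a submanifold with corners $\Delta\subsetneq V$ and a bijective local diffeomorphism $H:\Delta\to V$, the \emph{rescaling map}, such that:
\begin{itemize}
\item the first return time $\tau$ of $g$ to $\Delta$ is bounded and $G=H\circ g^\tau\circ H^{-1}$,
\item $\bigcup_{i\ge0}g^i(\Delta)=V$.
\end{itemize}
\end{definition}

Let $M$ be a compact connected manifold of positive dimension, possibly with boundary, endowed with a smooth volume $\mu_M$. We endow $V=\T\times M$ with $\mu=d\theta\otimes\mu_M$. Let $\Diff_c(V)$ be the group of maps joined to $\id$ by an isotopy compactly supported in $\Int V$. For $\sigma>0$ put
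\[R_\sigma(\theta,y)=(\theta+\sigma,y),\qquad \Delta_\sigma=[0,\sigma)\times M,\qquad H_\sigma(\theta,y)=(\theta/\sigma,y).\]
The main theorem of \cite{BGH25} says that every $G\in\Diff_c(V)$ is a total renormalization of a close to identity map $g$. If $G$ preserves $\mu$, their map $g$ preserves some smooth volume, but this volume depends on $g$. They asked whether the theorem holds in the area preserving or symplectic categories. We prove:

\begin{theo}\label{thmB}
Assume that $M$ is not an interval, and let $G\in\Diff_c(\T\times M)$ preserve $\mu$. Every neighborhood of $\id\in\Diff^\infty(\T\times M)$ contains a map $g$ which preserves $\mu$ and of which $G$ is a total renormalization. Moreover, for some $\sigma$, the rescaling map is $H_\sigma:\Delta_\sigma\to\T\times M$ and $g=R_\sigma$ on $\Delta_\sigma$.
\end{theo}

In particular the answer is positive for area preserving maps of $\T^2$. Theorem \ref{main} below adds that the distance from $g$ to the identity is polynomially small in the return time.

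We now discuss the optimality of Theorem \ref{thmB}. As stated, it fails when $M$ is an interval, for every $G$ which does not preserve each horizontal circle:

\begin{proposition}\label{annulus}
There is $C>0$ with the following property. Let $g$ be an area preserving diffeomorphism of $\A=\T\times[0,1]$ with $\epsilon:=\|g-\id\|_{C^3}\le1/C$. Assume that $g=R_\sigma$ on $\Delta_\sigma$, with $0<\sigma\le1/2$, and that $G$ is a total renormalization of $g$ with rescaling map $H_\sigma$. Then
\[\int_\A|y\circ G-y|\,d\theta\,dy\le C\epsilon .\]
\end{proposition}
\begin{proof}
As in \cite{AFLXZ20}, the absence of fixed points will bound the displacement in terms of the flux. Write $g(\theta,y)=(\Theta,Y)$. Since $\epsilon$ is small, $(\theta,Y)$ are global coordinates on $\A$. The form $(y-Y)\,d\theta+(\Theta-\theta)\,dY$ is closed and vanishes along the boundary circles. So it is the differential of a function $S(\theta,Y)$ which is constant on each of them, say $0$ on the lower one. On $\Delta_\sigma$ we have $S=\sigma Y$, hence $S=\sigma$ on the upper circle.

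A critical point of $S$ would give a fixed point of $g$, and there is none because every orbit meets $\Delta_\sigma$. Therefore $0\le S\le\sigma$. Also $\|S\|_{C^4}=O(\epsilon)$, so by interpolation
\[\|S\|_{C^1}=O(\sigma^{3/4}\epsilon^{1/4})\qand\|S\|_{C^2}=O(\sigma^{1/2}\epsilon^{1/2}).\]
By Taylor's formula at $(\theta,Y)$, both $S(\Theta,Y)$ and $S(\theta,y)$ are equal to $(S+\partial_1S\,\partial_2S)(\theta,Y)$ up to $O(\|S\|_{C^2}\|S\|_{C^1}^2)=O(\epsilon\sigma^2)$. Thus $|S\circ g-S|=O(\epsilon\sigma^2)$, and on $\Delta_\sigma$ we get $|y\circ g^\tau-y|=O(\epsilon\sigma\tau)$. We conclude by integrating, since $\int_{\Delta_\sigma}\tau=1$ by Kac's formula and $H_\sigma$ multiplies areas by $1/\sigma$.
\end{proof}

In higher dimension the symplectic question has a negative answer, whatever the rescaling map. The following is proved in Appendix \ref{app}.

\begin{proposition}\label{tori}
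For every even $d\ge4$, there is a symplectomorphism of the standard torus $\T^d$ which is isotopic to the identity and is not a total renormalization of any symplectomorphism.
\end{proposition}

\subsection{Applications and open problems}
\paragraph{Ergodicity near the identity.}
Theorem \ref{thmA}, applied to Katok's Bernoulli map of the disk \cite{Kat79}, gives a new proof of Herman's positive entropy conjecture, which is a theorem of Berger and Turaev \cite{BT19}. In both proofs the entropy is carried by a small part of the disk. On the torus, Theorem \ref{thmB} gives more:

\begin{corollary}\label{corC}
Every neighborhood of $\id\in\Diff^\infty(\T^2)$ contains a map which preserves the Lebesgue measure, is ergodic for it, and has nonzero Lyapunov exponents almost everywhere.
\end{corollary}

In \cite{BGH25} this is obtained for a smooth measure depending on the map. For related examples on manifolds of dimension at least $5$, see \cite{CHY23}.

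\paragraph{Remaining cases.}
Proposition \ref{annulus} concerns only the rescaling maps $H_\sigma$. We do not settle the following:
\begin{question}
Is there an area preserving $G\in\Diff_c(\A)$ which is not a total renormalization, for any rescaling map, of area preserving maps arbitrarily close to the identity?
\end{question}
Unlike that of \cite{BGH25}, our proof loses derivatives. So we also leave open:
\begin{question}
Do Theorems \ref{thmA} and \ref{thmB} hold in the $C^r$-topology for maps $G$ which are only of class $C^r$?
\end{question}

\subsection{Sketch of proof}
\paragraph{Plugins and gates.}
We keep from \cite{BGH25} the notion of plugin and the idea of composing outputs by placing plugins one after the other. A \emph{gate} is a piece of plugin which occupies a short interval of the $\theta$-axis. In \cite{BGH25}, exactness comes from widening the renormalization domain to a fixed size. A conservative map cannot do this. With a step $\sigma$, only perturbations of size a power of $\sigma$ can be inserted directly. We therefore need an approximation of $G$ whose error decreases faster than any power of its cost.

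\paragraph{Waves.}
In Section \ref{secwaves} we write a map supported in a toral chart as a product of $O(n^3)$ factors. Each factor is either generated by a single Fourier mode or $O(n^{-L})$-close to the identity, and $L$ is arbitrary. Approximations by shears appear in \cite{Tur03,Zen18,BT25a}, and high order splitting is classical in numerical analysis \cite{Suz90}. What matters here is that the exponent $3$ does not depend on $L$.

\paragraph{Resonances.}
A map commuting with the rotations $R_t$ is easy to realize, by a suspension as in \cite{NRT78}. A Fourier mode commutes instead with the flow of some $\partial_\theta-a\partial_{y_1}$, where $y_1$ is an angle on $M$. To realize it, we let the plugin rotate $y_1$ by $a$ at each step, and insert a perturbation commuting with this rotation, in the spirit of \cite{AK70}. The slope $a$ must be small, and a large twist makes all the slopes small at once. This is done in Section \ref{secgates}. An interval has no angle, which explains the exception in Theorem \ref{thmB}.

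\paragraph{The symplectic case.}
In Section \ref{secsymp} each mode is written as a product of shears depending only on positions or only on momenta. As in \cite{Tur03,GST07}, such a shear is a small perturbation on a box which is very thin in the appropriate directions. We pass from one shape of box to the other by changing the speed of a Hamiltonian flow, at a polynomial cost.

\section{Plugins and gates}
\subsection{Plugins}\label{subplug}
From now on $d=\dim V$. If $M$ is not orientable, $\mu_M$ is a density and differential forms are twisted by the orientation bundle.

A \emph{potential} is a smooth family $\alpha=(\alpha_t)_{t\in[0,1]}$ of $(d-2)$-forms supported in a compact subset of $\Int V$. It generates the divergence free field $X_t$ defined by $i_{X_t}\mu=d\alpha_t$. We denote its flow by $\Phi^t_\alpha$ and put $\Phi_\alpha=\Phi_\alpha^1$. We use the same notation for the lifted flow on a covering space, and for time dependent Hamiltonians on a symplectic manifold. In both settings:
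\begin{equation}\label{rule}
\begin{aligned}
\Phi^t_\alpha\circ\Phi^t_\gamma\ &\text{ is generated by }\ \alpha_t+(\Phi^t_\alpha)_*\gamma_t,\\
(\Phi^t_\alpha)^{-1}\circ\Phi^t_\gamma\ &\text{ is generated by }\ (\Phi^t_\alpha)^*(\gamma_t-\alpha_t).
\end{aligned}
\end{equation}
We write $\|\cdot\|_p$ for the $C^p$-norm, taken uniformly in $t$. We freely use the chain rule and Gronwall's lemma. In particular, if $p\ge1$ and $\int\|X_t\|_p\,dt$ is bounded, then the flow of $X_t$ and its inverse are $O(\int\|X_t\|_p\,dt)$-close to $\id$ in the $C^p$-norm.

The next definition is that of \cite{BGH25}, except that the step need not be a power of $2$.

\begin{definition}
A \emph{plugin} of \emph{step} $\sigma\in(0,1/2]$ is a diffeomorphism $g$ of $\T\times M$ such that $g=R_\sigma$ on $\Delta_\sigma$, the return time $\tau$ to $\Delta_\sigma$ is bounded, and $\bigcup_{i\ge0}g^i(\Delta_\sigma)=\T\times M$. Its \emph{output} is $H_\sigma\circ g^\tau\circ H_\sigma^{-1}$.
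\end{definition}

\begin{theo}[Main]\label{main}
Assume that $M$ is not an interval and let $G\in\Diff_c(\T\times M)$ be conservative. There is $\rho\in\R$ with the following property. For every $r\ge1$ and every large integer $N$, the map $G$ is the output of a conservative plugin $g_N$ of step $\sigma=1/(N-\rho)$ such that
\[\|g_N-\id\|_r=O(N^{-1/S}),\]
where $S>0$ depends only on $r$.

If $G=\Phi_\alpha$ for a potential $\alpha$ supported in $(0,1)\times\Int M$, we can take $\rho=0$, $\tau\equiv N$, and $g_N=R_\sigma$ outside $\T\times K_0$, where $K_0\subset\Int M$ is compact and independent of $N$.
\end{theo}

\subsection{Proof of the corollaries of the main theorem}\label{subcor}
Theorem \ref{thmB} follows at once, since a $C^\infty$-neighborhood of $\id$ contains a $C^r$-ball for some $r$.

\begin{proof}[Proof of Corollary \ref{corC}]
Katok \cite{Kat79} constructed a $C^\infty$-diffeomorphism $G$ of $\T^2$ which is isotopic to $\id$, preserves the Lebesgue measure and is Bernoulli for it. Let $g$ be given by Theorem \ref{thmB}. The map $H_\sigma$ sends the normalized area of $\Delta_\sigma$ to the area of $\T^2$, so $g^\tau$ is ergodic and has positive entropy. A $g$-invariant set is the orbit of its trace on $\Delta_\sigma$, so $g$ is ergodic. Its entropy is positive by Abramov's formula. By Ruelle's inequality one exponent is positive, and the sum of the two exponents is zero.
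\end{proof}

For Theorem \ref{thmA} we need two standard facts.

\begin{lemma}\label{extend}
\begin{enumerate}
\item A volume and orientation preserving (resp.\ symplectic) embedding $G:\B^d\to\R^d$ is the restriction of $\Phi_\alpha$, for a compactly supported potential (resp.\ Hamiltonian) $\alpha$ on $\R^d$.
\item There is an embedding $\jmath:\T\times[-1,1]^{d-1}\to\Int\B^d$ which has constant Jacobian, is a homothety near the origin, and is conformally symplectic if $d$ is even.
\end{enumerate}
\end{lemma}
\begin{proof}
1. The maps $z\mapsto G(0)+(G(tz)-G(0))/t$ join $G$ to an affine map. The latter is joined to $\id$ among affine maps of the same kind. We obtain a smooth isotopy $G_t$. By Poincar\'e's lemma, its generating field has a potential (resp.\ Hamiltonian) on $G_t(\B^d)$, smooth in $t$. We extend it with compact support.

2. Polar coordinates give a symplectic embedding $\iota:\T\times[-1,1]\to\R^2$. By the first item, the germ of $\iota^{-1}$ at $\iota(0,0)$ extends to a symplectomorphism of $\R^2$. Composing with it, we can assume that $\iota=\id$ near the origin. Now take the product with the identity of $[-1,1]^{d-2}$ and compose with a homothety of small ratio.
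\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} in the volume preserving case, for $d\ge3$]
Let $M=\B^{d-1}$ and let $\delta>0$ be small. By Lemma \ref{extend}, after conjugating by a homothety, $G$ is the restriction of $\Phi_\alpha$ to a ball, and both this ball and the support of $\alpha$ lie in $(0,1)\times\delta\B^{d-1}$. Let $g_N$ and $K_0$ be given by Theorem \ref{main}. We can assume that $K_0\supset\delta\B^{d-1}$.

Fix $\zeta\in C_c^\infty(\Int M)$ equal to $1$ near $K_0$. Let $g=g_N$ on the invariant set $\T\times K_0$, and $g(\theta,y)=(\theta+\sigma\zeta(y),y)$ elsewhere. Then $\jmath\circ g\circ\jmath^{-1}$, extended by the identity, is conservative and $C^r$-close to $\id$ for $N$ large. As $\tau\equiv N$, it has $G$ as a primitive renormalization, with $\psi=\jmath\circ H_\sigma^{-1}$. This map is affine on $(0,1)\times\delta\B^{d-1}$ because $\delta$ and $\sigma$ are small.
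\end{proof}

The symplectic case, which includes the case $d=2$, is treated in Section \ref{secsymp}.

\subsection{Gates}
We now work on $\R\times M$. Fix $\sigma>0$ and $r\ge1$. For a diffeomorphism $F$ commuting with $R_1$, put $F^\sigma=H_\sigma^{-1}\circ F\circ H_\sigma$; this map commutes with $R_\sigma$. For any diffeomorphism $h$, put
\[u(h)=R_\sigma^{-1}\circ h\circ R_\sigma\circ h^{-1}.\]
Then:
\begin{equation}\label{cocycle}
u(h_2\circ h_1)=u(h_2)\circ h_2\circ u(h_1)\circ h_2^{-1}.
\end{equation}

\begin{definition}
A \emph{gate} of step $\sigma$, \emph{window} $[\theta_-,\theta_+]$ and \emph{output} $F$ is a conservative diffeomorphism $h$ of $\R\times M$, moving the coordinate $\theta$ by a bounded amount, such that:
\begin{itemize}
\item $h=\id$ for $\theta\le\theta_-$, and $h=F^\sigma$ for $\theta$ large,
\item $u(h)$ is supported in $[\theta_-,\theta_+]\times M$.
\end{itemize}
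Its \emph{size} is $\|u(h)-\id\|_r$.
\end{definition}

The next two lemmas do not use the compactness of $M$.

\begin{lemma}\label{concat}
Let $h_1,h_2$ be gates of the same step, with outputs $F_1,F_2$. Assume that the window of $h_1$ ends no later than that of $h_2$ begins. Then $h_2\circ h_1$ is a gate with output $F_2\circ F_1$, whose window is the convex hull of the two windows. Moreover $u(h_2\circ h_1)=u(h_2)\circ u(h_1)$, and its size is the larger of the two sizes.
\end{lemma}
\begin{proof}
Apply \eqref{cocycle}, noting that $h_2=\id$ on the support of $u(h_1)$.
\end{proof}

\begin{lemma}\label{closing}
Let $h$ be a gate of step $\sigma\le1/2$ and output $F$, with window in $(\sigma,1)$. The restriction of $R_\sigma\circ u(h)$ to $[0,1)\times M$ induces a conservative plugin $g$ of step $\sigma$, whose output is induced by $R_{-1/\sigma}\circ F$.

For $z\in[0,1)\times M$, the return time of $x=H_\sigma^{-1}(z)$ is the integer $\tau$ such that $R_{\tau-1/\sigma}\circ F(z)\in[0,1)\times M$. For $0\le i\le\tau$, the point $g^i(x)$ is the projection of $h\circ R_\sigma^i(x)$.
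\end{lemma}
\begin{proof}
Let $f=R_\sigma\circ u(h)=h\circ R_\sigma\circ h^{-1}$. Every $f$-orbit goes from $-\infty$ to $+\infty$. Moreover $f$ sends $\{\theta\ge0\}$ onto $\{\theta\ge\sigma\}$, and $\{\theta\ge1\}$ onto $\{\theta\ge1+\sigma\}$. Hence every orbit meets each of $\Delta_\sigma$ and $R_1(\Delta_\sigma)$ exactly once. Its points in $[0,1)\times M$ are those from the first of these two visits until just before the second. So the iterates of $\Delta_\sigma$ by $g$ cover $\T\times M$, and the second visit is the first return.

To the right of the window we have $f=R_\sigma$, so $h^{-1}\circ R_\sigma=R_\sigma\circ h^{-1}$ there. It follows that $h^{-1}=(F^\sigma)^{-1}$ on this whole region. For $x\in\Delta_\sigma$ we have $f^i(x)=h\circ R_\sigma^i(x)$, and therefore $f^\tau(x)=F^\sigma\circ R_\sigma^\tau(x)$. This gives
\[H_\sigma\circ R_{-1}\circ f^\tau(x)=R_{\tau-1/\sigma}\circ F(z).\]
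The lemma follows. The time $\tau$ is bounded since $F$ moves the first coordinate by a bounded amount.
\end{proof}

\section{Factorization into waves}\label{secwaves}
In this section the manifold is $\T^e\times D$, with coordinates $(x,y')$, and $K\subset D$ is compact. We treat two cases together:
\begin{itemize}
\item[(V)] $e=2$, $D$ is an open ball of $\R^{d-2}$ (a point if $d=2$), and we use potentials for the standard volume;
\item[(H)] $e=d$ is even, $D$ is a point, and the word potential stands for Hamiltonian.
\end{itemize}
A \emph{wave} of frequency $k\in\Z^e$ is a potential of the form $\mathrm{Re}(e^{2\pi i k\cdot x}c_t)$, where the complex forms $c_t$ are invariant by the translations of $\T^e$.

\begin{proposition}\label{factor}
Let $\alpha$ be a potential supported in $\T^e\times K$ and let $L\ge1$ be an integer. For every $n\ge1$ there are $J=O(n^{e+1})$ potentials $\gamma_j$, supported in $\T^e\times K$, such that on the universal cover
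\[\Phi_\alpha=\Phi_{\gamma_J}\circ\dots\circ\Phi_{\gamma_1}.\]
Each $\gamma_j$ is either a wave of frequency $|k|\le n$ with $\|\gamma_j\|_p=O(1)$ for all $p$, or a \emph{remainder}, that is, $\|\gamma_j\|_p=O(n^{-L})$ for all $p$. Each partial product $\Phi_{\gamma_j}\circ\dots\circ\Phi_{\gamma_1}$ is $O(1/n)$-close to some $\Phi_\alpha^t$ in the $C^0$-norm. The constants depend on $\alpha$, $L$ and $p$, but not on $n$ or $j$.
\end{proposition}
\begin{proof}
We first describe one step of the construction. Let $l\ge1$ and let $\beta$ be a potential supported in $\T^e\times K$, with $\|\beta\|_p=O(n^{-l})$ for all $p$. Expand it in Fourier series in $x$. This writes $\beta$ as a sum of waves $\beta^k$, supported in $\T^e\times K$, with
\[\|\beta^k\|_p\le C_{p,m}(1+|k|)^{-m}\|\beta\|_{p+m}\qquad\text{for all }p,m.\]
Enumerate the waves with $|k|\le n$ as $w_1,\dots,w_I$, where $I=O(n^e)$. For all $p$,
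\begin{equation}\label{sums}
\sum_i\|w_i\|_p=O(n^{-l})\qand\Big\|\beta-\sum_iw_i\Big\|_p=O(n^{-l-1}).
\end{equation}
Put $P_i^t=\Phi^t_{w_1}\circ\dots\circ\Phi^t_{w_i}$ and $P_0^t=\id$. The map $P_i^t$ is obtained by following $i$ fields in succession, and the sum of their $C^p$-norms is $O(n^{-l})$. So $P_i^t$ and its inverse are $O(n^{-l})$-close to $\id$ in every $C^p$-norm, uniformly in $i$ and $t$. Consequently
\[\|(P^t_{i-1})_*w_i-w_i\|_p=O(n^{-l}\|w_i\|_{p+1}).\]
By \eqref{rule} we have $\Phi^t_\beta=P^t_I\circ\Phi^t_{\beta'}$, where
\[\beta'=(P_I^t)^*\Big(\beta-\sum_i(P^t_{i-1})_*w_i\Big).\]
This potential is supported in $\T^e\times K$. By \eqref{sums}, $\|\beta'\|_p=O(n^{-l-1}+n^{-2l})=O(n^{-l-1})$ for all $p$.

Now cut $[0,1]$ into $n$ equal intervals. Then $\Phi_\alpha$ is the product of the time one maps of the potentials $n^{-1}\alpha_{(i+t)/n}$, $0\le i<n$, whose norms are $O(1/n)$. To each of them apply the above step $L$ times, with $l=1,\dots,L$. This produces a block made of $O(n^e)$ waves and one remainder. Within a block the sum of the norms is $O(1/n)$, which gives the assertion on partial products.
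\end{proof}

\section{Construction of conservative gates}\label{secgates}
We fix $r\ge1$. The letter $C$ denotes large constants depending only on $r$, on $M$, and on the tubes introduced below. We write $(s,y)$ for the coordinates in which outputs are expressed, so that $s=\theta/\sigma$.

In the next three lemmas, all gates have step $\sigma$, and the window is a prescribed interval of length $\ell\le1$. The hypotheses are invariant by translation, so in the proofs we take it to be $[0,\ell]$. We fix a smooth $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$.

\subsection{Maps commuting with the rotations, and small maps}
\begin{lemma}\label{invariant}
Let $Y_t,W_t$ be fields on $M$, tangent to $\partial M$, with $\Div Y_t=0$. Put $\nu_t=\Div W_t$. Assume that the $C^{r+1}$-norms of $Y_t$, $W_t$ and $\nu_t$ are at most an integer $B\ge1$, and that $\sigma\le\ell/(10B)$. Then the time one map $F$ of $\nu_t(y)\partial_s+Y_t(y)$ is the output of a gate of size at most $C\sigma(B/\ell)^{r+1}$. This gate commutes with every conservative diffeomorphism of $M$ which preserves all the $Y_t$ and $W_t$.
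\end{lemma}
\begin{proof}
Cut both the time interval and the window into $B$ equal pieces. By Lemma \ref{concat}, it suffices to treat the case $B=1$. The map $F^\sigma$ is generated by $\sigma\nu_t\partial_\theta+Y_t$. Let $h$ be the time one map of
\[Z_t=\chi(\theta/\ell)\,(\sigma\nu_t\partial_\theta+Y_t)-\frac\sigma\ell\,\chi'(\theta/\ell)\,W_t .\]
This field is divergence free, tangent to the boundary, and has the required symmetries. Its flow moves $\theta$ by at most $\sigma$. So $h=\id$ for $\theta\le\ell/3$, and $h^{\pm1}=(F^\sigma)^{\pm1}$ for $\theta\ge2\ell/3+\sigma$. Hence $u(h)$ is supported in $[\ell/3-\sigma,2\ell/3+2\sigma]\times M$, and $h$ is a gate with output $F$.

In the coordinates $(\vartheta,y)=(\theta/\ell,y)$, the field $Z_t$ is bounded in the $C^{r+1}$-norm. So are $h-\id$ and $h^{-1}-\id$, and thus $h_*\partial_\vartheta$ is bounded in the $C^r$-norm. The map $h\circ R_\sigma\circ h^{-1}$ is the time $\sigma/\ell$ map of the latter field. Therefore $u(h)$ is $C\sigma/\ell$-close to $\id$ in the $C^r$-norm of these coordinates. Returning to $(\theta,y)$ costs a factor at most $\ell^{-r}$.
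\end{proof}

\begin{lemma}\label{small}
Let $\alpha$ be a potential on $\T\times M$ with $\|\alpha\|_{r+2}\le\sigma^{r+3}$, and let $\sigma\le\ell/C$. Then $\Phi_\alpha$ is the output of a gate of size at most $C\sigma$.
\end{lemma}
\begin{proof}
The map $(\Phi_\alpha)^\sigma$ is generated by $\sigma H_\sigma^*\alpha$. Let $h$ be the time one map generated by $\chi(\theta/\ell)\,\sigma H_\sigma^*\alpha$. The $C^{r+2}$-norm of this form is at most $C\sigma^{-r-2}\|\alpha\|_{r+2}\le C\sigma$. So $h^{\pm1}$, and hence $u(h)$, are $C\sigma$-close to $\id$ in the $C^r$-norm. As in the previous proof, $u(h)$ is supported in the window.
\end{proof}

\subsection{Resonant gates}
A \emph{tube} is an open subset of $\Int M$ with coordinates $(y_1,y')\in\T\times D$ in which $\mu_M$ has constant density, together with a closed ball $K\subset D$. Here $D$ is an open ball of $\R^{d-2}$. If $M$ is a circle, the tube is $M$ itself. Given a tube, we fix $\zeta\in C_c^\infty(D)$ equal to $1$ near $K$ and put
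\[\Psi^t(y_1,y')=(y_1+t\zeta(y'),y').\]
Extended by the identity, this is a conservative flow on $M$. We let it act on the second factor of $\R\times M$.

\begin{lemma}\label{resonant}
Let $\alpha$ be a potential on $\T\times M$, supported in $\T\times\T\times K$ and invariant by the flow of $\partial_s-a\partial_{y_1}$. Assume that
\[|a|\le\ell^r,\qquad\|\alpha\|_{r+2}\le B\quad\text{with }B\ge1,\qquad\sigma\le C^{-1}(\ell/B)^{r+1}.\]
Then $\Phi_\alpha$ is the output of a gate of size at most $C\big(|a|\ell^{-r}+\sigma(B/\ell)^{r+1}\big)$.
\end{lemma}
\begin{proof}
Lift $\alpha$ to $\R\times M$ and let $\alpha'$ be its image by $A_1(s,y)=(s,\Psi^{as}(y))$. Near the support of $\alpha$, the map $A_1$ is linear and sends $\partial_s-a\partial_{y_1}$ to $\partial_s$. Hence $\alpha'$ is independent of $s$ and $\|\alpha'\|_{r+2}\le CB$. As $\alpha$ is invariant by $R_1$, the form $\alpha'$ is invariant by $A_1R_1A_1^{-1}=\Psi^aR_1$. It is therefore invariant by $\Psi^a$.

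The field of $\alpha'$ has the form $\nu_t\partial_s+Y_t$ with $\Div Y_t=0$. Define $W_t$ by $i_{W_t}\mu_M=\alpha'_t|_{\{0\}\times M}$. Restricting the identity $i_{\nu_t\partial_s+Y_t}\mu=d\alpha'_t$ to $\{0\}\times M$ gives $\nu_t=\Div W_t$. Both $Y_t$ and $W_t$ are invariant by $\Psi^a$. So Lemma \ref{invariant} provides a gate $h'$ which has window $[\ell/3,2\ell/3]$, output $A_1\Phi_\alpha A_1^{-1}$, size at most $C\sigma(B/\ell)^{r+1}$, and which commutes with $\Psi^a$.

Let $A_0(\theta,y)=(\theta,\Psi^{a\theta/\sigma}(y))$ and $h''=A_0^{-1}h'A_0$. Then $h''=\id$ for $\theta\le0$, and $h''=(\Phi_\alpha)^\sigma$ for $\theta$ large. Since $A_0R_\sigma A_0^{-1}=\Psi^aR_\sigma$ and $h'$ commutes with $\Psi^a$,
\[h''R_\sigma h''^{-1}=A_0^{-1}\,\Psi^aR_\sigma\,u(h')\,A_0=R_\sigma\,A_0^{-1}u(h')A_0 .\]
Thus $u(h'')=A_0^{-1}u(h')A_0$. This map need not be close to $\id$, so we conjugate it back by a cut off version of $A_0$. Fix a smooth function $b$ supported in $[1/4,3/4]$, with $b(\vartheta)=\vartheta$ on $[1/3,2/3]$. Put
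\[A(\theta,y)=\big(\theta,\Psi^{(a\ell/\sigma)\,b(\theta/\ell)}(y)\big)\qand h=A\circ h''.\]
The map $A$ is supported in $[\ell/4,3\ell/4]\times M$ and equals $A_0$ on $[\ell/3,2\ell/3]\times M$, which contains the support of $u(h')$. By \eqref{cocycle},
\[u(h)=u(A)\circ u(h').\]
Finally $u(A)(\theta,y)=(\theta,\Psi^{v(\theta)}(y))$, where
\[v(\theta)=a\int_0^1b'\Big(\frac{\theta+t\sigma}\ell\Big)\,dt .\]
The function $v$ is supported in $[0,\ell]$ and $\|v\|_r\le C|a|\ell^{-r}$. So $h$ is a gate with the required output and size.
\end{proof}

\subsection{Proof of the main theorem}
A \emph{box} is a subset $P\times K$ of a tube, where $P\subsetneq\T$ is a closed arc. Every point of $\Int M$ lies in the interior of a box. This is clear if $M$ is a circle. If $\dim M\ge2$, take a chart in which $\mu_M$ is the Lebesgue measure and a small round circle through the point. Near this circle, use as coordinates the angle, the squared radius and the remaining linear coordinates.

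\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: reduction to maps supported over boxes.}
By Moser's method \cite{Mos65}, applied to an isotopy from $\id$ to $G$, the map $G$ is the time one map of a divergence free field $X_t$ compactly supported in $\Int V$. Let $\tilde G$ be the corresponding lift to $\R\times M$.

Let $\bar X_t$ be the average of $X_t$ under the rotations. We write
\[\bar X_t=(\rho_t+\nu_t(y))\,\partial_s+Y_t(y),\]
where $\rho_t\in\R$, the function $\nu_t$ has zero mean, and $\Div Y_t=0$. Solving a Neumann problem gives $\nu_t=\Div W_t$ with $W_t$ tangent to $\partial M$. So the time one map of $\bar X_t$ is $R_\rho\circ F_0$, where $\rho=\int_0^1\rho_t\,dt$ and $F_0$ is as in Lemma \ref{invariant}.

By Cartan's formula,
\[i_{X_t}\mu-R_v^*i_{X_t}\mu=-d\int_0^vR_w^*\,i_{\partial_s}i_{X_t}\mu\;dw .\]
Averaging over $v\in[0,1]$ shows that $X_t-\bar X_t$ has a potential. So does its pull-back by the flow of $\bar X_t$. Hence $\tilde G=R_\rho\circ F_0\circ\Phi_\alpha$ for some potential $\alpha$. If $G$ is given by a potential from the start, we take $\rho=0$ and $F_0=\id$.

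We now fragment $\Phi_\alpha$ by the classical argument of Thurston and Banyaga \cite{Ban97}. Choose finitely many functions $\varphi_j$ on $M$, each supported in the interior of a box, whose sum is $1$ over the support of $\alpha$. By cutting the time interval we can assume that $\alpha$ is small. Put $\alpha^j=(\varphi_1+\dots+\varphi_j)\alpha$ and $\alpha^0=0$. By \eqref{rule}, $(\Phi^t_{\alpha^{j-1}})^{-1}\circ\Phi^t_{\alpha^j}$ is generated by $(\Phi^t_{\alpha^{j-1}})^*(\varphi_j\alpha)$. This potential is supported over the interior of the $j$-th box. Therefore
\begin{equation}\label{frag}
\tilde G=R_\rho\circ F_0\circ F_1\circ\dots\circ F_m,
\end{equation}
where each $F_i$, $i\ge1$, is generated by a potential supported over the interior of a box. This decomposition is independent of $r$ and $N$.

\medskip\noindent\emph{Step 2: choice of the parameters.}
Let $\sigma=1/(N-\rho)$ and
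\[S=(r+1)\big((4r+1)(r+4)+4\big)+1,\qquad L=S(r+3)+(4r+1)(r+4),\]
\[n=\lfloor\sigma^{-1/S}\rfloor,\qquad\ell=n^{-4},\qquad q=n^{4r+1},\qquad B=q^{r+4}.\]
For $N$ large we have $(2n)^{-S}\le\sigma\le n^{-S}$, and so
\begin{equation}\label{param}
\sigma(B/\ell)^{r+1}\le\frac1n,\qquad\frac{\ell^{-r}}q=\frac1n,\qquad q^{r+3}n^{-L}=o(\sigma^{r+3}).
\end{equation}

\medskip\noindent\emph{Step 3: making the slopes small.}
Let $\Phi_\beta$ be one of $F_1,\dots,F_m$, with box $P\times K$. Near this box we regard $y_1$ as a real function. Fix a field $W$, compactly supported in the tube and equal to $\frac12y_1^2\partial_{y_1}$ near the box. Then $\nu=\Div W$ equals $y_1$ there. Put
\[T_q(s,y)=(s+q\nu(y),y)\qand\Gamma_q(s,y_1,y')=(s+qy_1,y_1,y').\]
As $q$ is an integer, $\Gamma_q$ is an automorphism of $\T^2\times D$. It agrees with $T_q$ near the support of $\beta$, so $T_{q*}\beta=\Gamma_{q*}\beta$. Apply Proposition \ref{factor}, case (V), to $\beta$ and conjugate the factorization by $\Gamma_q$. We obtain on $\R\times M$:
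\begin{equation}\label{twisted}
\Phi_\beta=T_q^{-1}\circ\Phi_{\Gamma_{q*}\gamma_J}\circ\dots\circ\Phi_{\Gamma_{q*}\gamma_1}\circ T_q,\qquad J=O(n^3).
\end{equation}
Note that $\|\Gamma_{q*}\gamma\|_{r+2}\le Cq^{r+3}\|\gamma\|_{r+2}$.

If $\gamma_j$ is a wave of frequency $(k_1,k_2)$, then $\Gamma_{q*}\gamma_j$ is a wave of frequency $(k_1,k_2-qk_1)$. It is invariant by the flow of $\partial_s-a\partial_{y_1}$, where $a=0$ if $k_1=0$, and $a=k_1/(k_2-qk_1)$ otherwise. Since $|k_2|\le n\le q/2$, we have $|a|\le2/q$ in both cases.

\medskip\noindent\emph{Step 4: assembling the gates.}
By \eqref{frag} and \eqref{twisted}, $R_{-\rho}\circ\tilde G$ is a product of $O(n^3)$ factors. For $N$ large we can assign to them, in the order in which they act, consecutive windows of length $\ell=n^{-4}$ inside $[1/4,3/4]$. By \eqref{param}, each factor is the output of a gate of size $O(1/n)$ in its window:
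\begin{itemize}
\item for $F_0$ and the twists $T_q^{\pm1}$, by Lemma \ref{invariant};
\item for the waves, by Lemma \ref{resonant};
\item for the remainders, by Lemma \ref{small}.
\end{itemize}
By Lemma \ref{concat}, $R_{-\rho}\circ\tilde G$ is the output of a gate of size $O(1/n)$. Lemma \ref{closing} gives a conservative plugin $g_N$ with $\|g_N-\id\|_r=O(1/n)=O(N^{-1/S})$. Its output is induced by $R_{-1/\sigma-\rho}\circ\tilde G=R_{-N}\circ\tilde G$, so it is $G$.

Finally assume that $G$ is generated by a potential supported in $(0,1)\times\Int M$. Then $\rho=0$ and $\tilde G$ preserves $[0,1)\times M$, so $\tau\equiv N$ by Lemma \ref{closing}. Also $F_0=\id$, and all the other gates are supported over fixed compact subsets of finitely many tubes. We let $K_0$ be the union of these subsets.
\end{proof}

\section{Symplectic maps of the ball}\label{secsymp}
Let $d$ be even. We write points of $\R^d$ as $(x,\xi)\in\R^{d/2}\times\R^{d/2}$, with $x=(s,x')$ and $\xi=(\xi_1,\xi')$. Hamilton's equations for $\gamma$ are $\dot x=\partial_\xi\gamma$, $\dot\xi=-\partial_x\gamma$.

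Let $G$ be a symplectic embedding of $\B^d$. By Lemma \ref{extend}, after conjugating by a homothety, $G$ is the restriction of $\Phi_\alpha$ to a ball, and both this ball and the support of $\alpha$ lie in $Q=[1/4,3/4]^d$.

\subsection{Reduction to shears}
\begin{lemma}\label{shears}
Let $L\ge1$. For $n$ large there are $J=O(n^{d+1})$ Hamiltonians $\gamma_j$, all $\Z^d$-periodic, such that $\Phi_\alpha=\Phi_{\gamma_J}\circ\dots\circ\Phi_{\gamma_1}$ on $Q$. Each $\gamma_j$ is of one of the following types, the bounds holding for all $p$:
\begin{itemize}
\item[(a)] $\gamma_j$ depends only on $(t,x)$, and $\|\gamma_j\|_p=O(n)$;
\item[(b)] $\gamma_j$ depends only on $(t,\xi)$, and $\|\gamma_j\|_p=O(1)$;
\item[(c)] $\|\gamma_j\|_p=O(n^{-L})$.
\end{itemize}
\end{lemma}
\begin{proof}
Regard $\alpha$ as a function on $\T^d$ and apply Proposition \ref{factor}, case (H). The flow of $\alpha$ preserves $Q$, so for $n$ large all partial products send $Q$ into $Q'=[1/5,4/5]^d$. The remainders are of type (c).

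A wave has the form $\gamma_t=f_t(k_1\cdot x+k_2\cdot\xi)$. If $k_2=0$, it is of type (a). Otherwise the symmetric matrix
\[\Sigma=\frac{k_1k_2^T+k_2k_1^T}{|k_2|^2}-\frac{(k_1\cdot k_2)\,k_2k_2^T}{|k_2|^4}\]
satisfies $\Sigma k_2=k_1$ and has norm $O(n)$. Let $U(x,\xi)=(x,\xi+\Sigma x)$ and $\gamma^0_t(\xi)=\gamma_t(0,\xi)$. Then $\gamma^0$ is of type (b) and $\gamma=\gamma^0\circ U$, so $\Phi_\gamma=U^{-1}\circ\Phi_{\gamma^0}\circ U$.

Multiply $-\frac12\Sigma x\cdot x$ by a fixed function of $x$, supported in $(0,1)^{d/2}$ and equal to $1$ near $[1/5,4/5]^{d/2}$. Extend the result periodically. This gives a Hamiltonian $w$ of type (a) such that $\Phi_w=U$ for $x\in[1/5,4/5]^{d/2}$. As $U$ and $\Phi_w$ do not change $x$, we have $\Phi_\gamma(z)=\Phi_{-w}\circ\Phi_{\gamma^0}\circ\Phi_w(z)$ whenever $z$ and $\Phi_\gamma(z)$ are in $Q'$. So we can replace $\Phi_\gamma$ by these three factors.
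\end{proof}

\subsection{A flow which changes the shape of boxes}
Fix $r\ge1$ and put
\[\ell=n^{-d-2},\qquad\lambda=\ell^{r+3},\qquad\kappa=\lambda^{r+4}.\]
Choose $L$, independent of $n$, such that $\kappa^{-r-1}n^{-L}=1/n$, and apply Lemma \ref{shears}. For $n$ large, place consecutive intervals $I_j=[\theta_j,\theta_j+\ell]$, $1\le j\le J$, in $[1/4,1/2]$. Let $I_j'$ be the middle half of $I_j$. Put $c_j=\kappa/\lambda$ if $\gamma_j$ is of type (b), and $c_j=\lambda$ otherwise.

There is a smooth $1$-periodic function $c$ with values in $[\kappa/\lambda,\lambda]$ such that:
\begin{itemize}
\item $c=c_j$ on $I'_j$, and $c=\sqrt\kappa$ on $[-1/4,1/4]$;
\item $\|c\|_p=O(\lambda\ell^{-p})$ for all $p$;
\item $N:=\int_0^1d\theta/c$ is an integer.
\end{itemize}
Indeed, for the first two conditions interpolate between $\sqrt\kappa$ and $c_j$ with a fixed bump function rescaled to $I_j$. For the third, add to $1/c$ a multiple $t\in[0,1)$ of a fixed nonnegative bump function of integral $1$ supported in $[1/2,3/4]$.

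Let $\vartheta$ solve $\vartheta'=c(\vartheta)$ with $\vartheta(0)=0$. Then $\vartheta(s+N)=\vartheta(s)+1$. Define $\Lambda:(s,x',\xi_1,\xi')\mapsto(\theta,X',P_1,P')$ by
\begin{equation}\label{Lambda}
\theta=\vartheta(s),\quad X'=c(\theta)x',\quad P_1=\frac\kappa{c(\theta)}\big(\xi_1-c'(\theta)\,x'\cdot\xi'\big),\quad P'=\frac\kappa{c(\theta)}\,\xi' .
\end{equation}
It induces a diffeomorphism from $\R/N\Z\times\R^{d-1}$ to $\T\times\R^{d-1}$, and it pulls back $P_1\,d\theta+P'\cdot dX'$ to $\kappa\,\xi\cdot dx$. So it conjugates the flow of a Hamiltonian $\gamma$ to the flow of $\kappa\,\gamma\circ\Lambda^{-1}$. In particular it conjugates the translation $R_1=\Phi_{\xi_1}$ to $\Phi_E$, where
\[E=c(\theta)P_1+c'(\theta)\,X'\cdot P'.\]
On $\T\times[-1,1]^{d-1}$ we have $\|E\|_{r+1}=O(\lambda\ell^{-r-2})=O(\ell)$.

On $Q$, the map $\Lambda$ is the homothety of ratio $\sqrt\kappa$. On the slab $\{\vartheta(s)\in I_j'\}$, it agrees with an affine map $\Lambda_j$ whose linear part is $(x,\xi)\mapsto(c_jx,\kappa\xi/c_j)$.

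\subsection{Proof of Theorem \ref{thmA} in the symplectic case}
Let $\chi$ be as in Section \ref{secgates} and $\chi_j(\theta)=\chi((\theta-\theta_j)/\ell)$. Let $h_j^t$ be the flow of $\chi_j(\vartheta(s))\,\gamma_j$ and put $h_j=h_j^1$. This flow moves $s$ by $O(1)$. The interval $\vartheta^{-1}(I_j')$ extends by $\ell/(12c_j)\to\infty$ on both sides of the interval where $\chi_j\circ\vartheta$ varies. Hence $h_j^t$ is a gate of step $1$, with window $\vartheta^{-1}(I_j')$ and output $\Phi^t_{\gamma_j}$.

Let $h=h_J\circ\dots\circ h_1$. We apply Lemmas \ref{concat} and \ref{closing} with step $1$ on the circle $\R/N\Z$, which amounts to dividing $s$ by $N$. The map $R_1\circ u(h)$ induces a diffeomorphism $f$ of $\R/N\Z\times\R^{d-1}$. Since $\Phi_\alpha(Q)=Q$, every $z\in Q$ first returns to $[0,1)\times\R^{d-1}$ at time $N$, and
\begin{equation}\label{return}
f^N(z)=\Phi_\alpha(z),\qquad f^i(z)=h\circ R_i(z)\quad\text{for }0\le i\le N .
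\end{equation}

\paragraph{The conjugated map is close to the identity.}
The map $\Lambda_j$ conjugates $R_1$ to $R_{c_j}$, and $h_j^t$ to the flow of
\[\hat\gamma_j=\kappa\,\chi_j(\theta)\;\gamma_j\circ\Lambda_j^{-1}.\]
In type (a), the function $\gamma_j\circ\Lambda_j^{-1}$ depends only on $(\theta,X')/\lambda$. In type (b) it depends only on $(P_1,P')/\lambda$. In both cases $\|\hat\gamma_j\|_{r+2}=O(\kappa\lambda^{-r-2}n)=O(\lambda^2n)$. In type (c), the bound $\|D\Lambda_j^{-1}\|\le1/\kappa$ gives $\|\hat\gamma_j\|_{r+2}=O(\kappa^{-r-1}n^{-L})$. So in all cases
\[\|\hat\gamma_j\|_{r+2}=O(1/n).\]
As $u(h_j^t)$ is supported in the slab where $\Lambda=\Lambda_j$, we have
\[\hat u_j^t:=\Lambda\circ u(h_j^t)\circ\Lambda^{-1}=R_{c_j}^{-1}\circ\Phi^t_{\hat\gamma_j}\circ R_{c_j}\circ(\Phi^t_{\hat\gamma_j})^{-1}.\]
This isotopy is generated by
\[E_j=\hat\gamma_j\circ R_{c_j}-\hat\gamma_j\circ(\hat u_j^t)^{-1},\]
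and $\|E_j\|_{r+1}=O(1/n)$. Moreover $E_j$ vanishes for $\theta\notin I_j'$, because there $\hat u_j^t=\id$ and $\hat\gamma_j\circ R_{c_j}=\hat\gamma_j$. Let $E'=\sum_jE_j$, regarded as a Hamiltonian on $\T\times\R^{d-1}$. The supports are disjoint, so $\|E'\|_{r+1}=O(1/n)$ and
\[\Lambda\circ f\circ\Lambda^{-1}=\Phi_E\circ\Phi_{E'} .\]

\paragraph{Localization.}
Each $h_j$ moves points by $O(n)$, so $h$ moves points by $O(n^{d+2})=O(1/\ell)$. Hence $|x'|$ and $|\xi|$ are $O(1/\ell)$ along the orbit segments \eqref{return}. By \eqref{Lambda}, their images by $\Lambda$ satisfy
\[|X'|+|P_1|+|P'|=O(\lambda\ell^{-1}+\lambda^2\ell^{-3})\longrightarrow0 .\]
Fix a function $\eta$ of $(X',P_1,P')$, supported in $(-1,1)^{d-1}$ and equal to $1$ on $[-1/2,1/2]^{d-1}$. Put $g=\Phi_{\eta E}\circ\Phi_{\eta E'}$. Then $\|g-\id\|_r=O(1/n)$. For $n$ large, $g$ agrees with $\Lambda\circ f\circ\Lambda^{-1}$ on $\T\times[-1/4,1/4]^{d-1}$, and hence along the above orbit segments.

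Let $\jmath$ be given by Lemma \ref{extend}. The map $\jmath\circ g\circ\jmath^{-1}$, extended by the identity, is Hamiltonian, supported in $\Int\B^d$, and $O(1/n)$-close to $\id$ in the $C^r$-norm. By \eqref{return}, it has $G$ as a primitive renormalization, with $\psi=\jmath\circ\Lambda$. For $n$ large this map is a homothety on $Q$. As $r$ is arbitrary, Theorem \ref{thmA} is proved.\qed

\appendix
\section{An obstruction on symplectic tori}\label{app}
Let $V=\T^d$, with $d\ge4$ even, and let $\omega$ be the standard symplectic form, whose periods are integers. For a symplectomorphism $G$ isotopic to $\id$ and $u\in\Z^d$, let $\mathrm{Flux}_u(G)\in\R/\Z$ be the area of a cylinder bounded by a loop of class $u$ and its image. This is a continuous homomorphism in $G$. For the translation $T_v$ by $v$, it equals $\pm\omega(u,v)$.

\begin{lemma}\label{generic}
There is a symplectomorphism $G$ of $V$, isotopic to $\id$, such that:
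\begin{enumerate}
\item $G$ is minimal;
\item $\mathrm{Flux}_u(G)$ is irrational for every $u\in\Z^d\setminus\{0\}$;
\item every continuous $G$-invariant $2$-form is a constant multiple of $\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the Baire argument of \cite{AK70,FH77}. Let $\mathcal C$ be the $C^\infty$-closure of the set of maps $hT_vh^{-1}$, with $h$ Hamiltonian and $v\in\T^d$. The first two conditions define $G_\delta$ subsets of $\mathcal C$. These are dense, since both conditions hold when $v$ is totally irrational.

Fix $x_0\in V$. For $A\in\mathrm{Sp}(d,\R)$ and $\delta>0$, consider the open set of $G\in\mathcal C$ such that, for some $m$, the pair $(G^m(x_0),DG^m(x_0))$ is $\delta$-close to $(x_0,A)$. We claim that it is dense. Start from $hT_vh^{-1}$ with $v$ rational, and let $z=h^{-1}(x_0)$. Pick $z'$ close to $z$ and outside its finite $T_v$-orbit. There is a Hamiltonian map $h'$ which commutes with $T_v$, is the identity near $z$, fixes $z'$, and satisfies
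\[Dh'(z')=Dh(z')^{-1}\,A\,Dh(z).\]
It is obtained by repeating a local modification along the orbit of $z'$. For $v'$ totally irrational and close to $v$, the map $G=(hh')T_{v'}(hh')^{-1}$ is close to $hT_vh^{-1}$. If $z+mv'$ is close to $z'$, then $(G^m(x_0),DG^m(x_0))$ is close to $(h(z'),A)$. This proves the claim.

Take $G$ satisfying the first two conditions and lying in these open sets for a countable dense set of pairs $(A,\delta)$. If $\omega'$ is continuous and invariant, then $\omega'(x_0)$ is invariant by $\mathrm{Sp}(d,\R)$. So $\omega'(x_0)=c\,\omega$ for some $c$. The form $\omega'-c\,\omega$ vanishes on the dense orbit of $x_0$, hence everywhere.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tori}]
Let $G$ be given by Lemma \ref{generic}. Suppose that it is a total renormalization of a symplectomorphism $g$, with rescaling map $H:\Delta\to V$. Then $g$ has no periodic point, since $G$ has none.

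The set $O=H(\Int\Delta)$ is open and has full measure, and $H^{-1}$ is a diffeomorphism on it. By minimality, the open sets $O_m=G^{-m}(O)$, $m\in\Z$, cover $V$. Put $\phi_m=H^{-1}\circ G^m$ on $O_m$. On $O_m\cap O_{m'}$ we have $\phi_{m'}=g^j\circ\phi_m$, where $j$ is a bounded integer valued function. It is unique because $g$ has no periodic point. Its level sets are therefore closed, and so $j$ is locally constant.

Hence the germs of the maps $g^j\circ\phi_m$ form a covering space of $V$, and $g$ acts freely and transitively on its fibers. A section over the universal cover gives a local diffeomorphism $\phi:\R^d\to V$. Any two sections differ by a power of $g$. So, for a lift $\tilde G$ of $G$, there are a homomorphism $a:\Z^d\to\Z$ and an integer $N$ such that
\[\phi(x+u)=g^{a(u)}\circ\phi(x)\qand\phi\circ\tilde G=g^N\circ\phi .\]
The form $\phi^*\omega$ thus descends to a $G$-invariant form on $V$, and so $\phi^*\omega=c\,\omega$ with $c\ne0$. If $u,v\in\ker a$, then $\phi$ sends the parallelogram spanned by $u$ and $v$ to a $2$-cycle. Therefore
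\begin{equation}\label{periods}
c\,\omega(u,v)\in\Z\qquad\text{for all }u,v\in\ker a .
\end{equation}

\emph{Case $a=0$.} By \eqref{periods}, $c$ is an integer. On $O$ the map $H^{-1}$ has Jacobian $|c|^{d/2}\ge1$, so $\Delta$ has full measure in $V$. Thus $\Delta$ has no boundary point. Then $H$ is a diffeomorphism, so $\Delta$ is open and compact. This contradicts $\Delta\ne V$.

\emph{Case $a\ne0$.} The group $\ker a$ has rank $d-1>d/2$, so it is not isotropic. By \eqref{periods}, $c$ is rational. Choose $w\in\Z^d$ and $m\ge1$ with $a(w)+mN=0$, and let $\Gamma(x)=\tilde G^m(x)+w$. Then $\phi\circ\Gamma=\phi$.

Take $u\in\ker a\setminus\{0\}$. The maps $\phi$ and $\Gamma$ descend to $\R^d/\Z u$. In this space, consider a cylinder bounded by a loop of class $u$ and its image by $\Gamma$. Its area equals $m\,\mathrm{Flux}_u(G)$ modulo $1$, so it is irrational. But $\phi$ sends this cylinder to a $2$-cycle of $V$, whose area is an integer. This contradicts the fact that $c$ is rational and nonzero.
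\end{proof}

\begin{thebibliography}{AFLXZ20}
\bibitem[AK70]{AK70} D.~Anosov and A.~Katok. New examples in smooth ergodic theory. Ergodic diffeomorphisms. \emph{Trans. Moscow Math. Soc.} 23 (1970).
\bibitem[AFLXZ20]{AFLXZ20} A.~Avila, B.~Fayad, P.~Le Calvez, D.~Xu and Z.~Zhang. On mixing diffeomorphisms of the disc. \emph{Invent. Math.} 220 (2020).
\bibitem[Ban97]{Ban97} A.~Banyaga. \emph{The structure of classical diffeomorphism groups}. Kluwer, 1997.
\bibitem[BGH25]{BGH25} P.~Berger, N.~Gourmelon and M.~Helfter. Every diffeomorphism is a total renormalization of a close to identity map. \emph{Invent. Math.} (2025). arXiv:2210.09064.
\bibitem[BT19]{BT19} P.~Berger and D.~Turaev. On Herman's positive entropy conjecture. \emph{Adv. Math.} 349 (2019).
\bibitem[BT25a]{BT25a} P.~Berger and D.~Turaev. Generators of groups of Hamiltonian maps. \emph{Israel J. Math.} 267 (2025).
\bibitem[BT25b]{BT25b} P.~Berger and D.~Turaev. On Kolmogorov-typical properties of symplectic dynamics. Preprint, 2025.
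\bibitem[CHY23]{CHY23} J.~Chen, H.~Hu and Y.~Yang. A volume preserving nonuniformly hyperbolic diffeomorphism with arbitrary number of ergodic components and close to the identity. arXiv:2308.00297.
\bibitem[FH77]{FH77} A.~Fathi and M.~Herman. Existence de diff\'eomorphismes minimaux. \emph{Ast\'erisque} 49 (1977).
\bibitem[FS21]{FS21} B.~Fayad and M.~Saprykina. Realizing arbitrary $d$-dimensional dynamics by renormalization of $C^d$-perturbations of identity. arXiv:2103.15530.
\bibitem[GT10]{GT10} V.~Gelfreich and D.~Turaev. Universal dynamics in a neighborhood of a generic elliptic periodic point. \emph{Regul. Chaotic Dyn.} 15 (2010).
\bibitem[GST07]{GST07} S.~Gonchenko, L.~Shilnikov and D.~Turaev. Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps. \emph{Nonlinearity} 20 (2007).
\bibitem[Kat79]{Kat79} A.~Katok. Bernoulli diffeomorphisms on surfaces. \emph{Ann. of Math.} 110 (1979).
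\bibitem[Mos65]{Mos65} J.~Moser. On the volume elements on a manifold. \emph{Trans. Amer. Math. Soc.} 120 (1965).
\bibitem[NRT78]{NRT78} S.~Newhouse, D.~Ruelle and F.~Takens. Occurrence of strange Axiom A attractors near quasi periodic flows on $T^m$, $m\ge3$. \emph{Comm. Math. Phys.} 64 (1978).
\bibitem[RT71]{RT71} D.~Ruelle and F.~Takens. On the nature of turbulence. \emph{Comm. Math. Phys.} 20 (1971).
\bibitem[Suz90]{Suz90} M.~Suzuki. Fractal decomposition of exponential operators with applications to many-body theories and Monte Carlo simulations. \emph{Phys. Lett. A} 146 (1990).
\bibitem[Tur03]{Tur03} D.~Turaev. Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps. \emph{Nonlinearity} 16 (2003).
\bibitem[Tur15]{Tur15} D.~Turaev. Maps close to identity and universal maps in the Newhouse domain. \emph{Comm. Math. Phys.} 335 (2015).
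\bibitem[Zen18]{Zen18} R.~Zentner. Integer homology $3$-spheres admit irreducible representations in $\mathrm{SL}(2,\mathbb C)$. \emph{Duke Math. J.} 167 (2018).
\end{thebibliography}
\end{document}
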